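# A local action for the Robinson–Schensted shapes of a Poisson process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a Poisson process of intensity $\theta\rho$ in a square, and attach to each subregion the Young diagram that the Robinson–Schensted correspondence produces from its points. For constant $\rho$, Borodin and Olshanski found the joint law of the diagrams of the rectangles $[0,u]\times[0,v]$ when $(u,v)$ runs along a southeast-directed curve.

We prove a large deviation principle of speed $\theta$ for the diagrams of arbitrary subregions, in any relative position and for any continuous positive $\rho$. The rate function is explicit and local. It is the integral over the square of a relative entropy formed from the second derivatives of a local surface tension.

For the first rows the rate reduces to an elementary Lagrangian. This gives the multi-time lower tails of polynuclear growth and the lower tail of the longest increasing subsequence for non-uniform densities.

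## Introduction

The Robinson–Schensted correspondence turns a finite set of points in the plane into a Young diagram. For a Poisson process of intensity $\theta$ in the unit square, this diagram follows the poissonized Plancherel measure. Logan–Shepp [LS] and Vershik–Kerov [VK] found its limit shape by computing the cost of every shape. That cost is the *hook integral*.

Borodin and Olshanski [BO] studied the field of diagrams attached to the rectangles $[0,u]\times[0,v]$. Along a southeast-directed, or *space-like*, curve this field is a determinantal Markov process. In *time-like* directions the Markov property fails [BO, Remark 2.7]. The time-like fluctuations of the first row have since been found, see [JR], [DV], but those results do not concern the macroscopic shape.

The exact formulas are also lost when the density of points is not constant. Sjöstrand [Sj] proved that a limit shape still exists and solves a variational problem, whose integrand he defined by subadditivity. The survey [BFW] discusses this subject.

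In this paper we find the functional that replaces the hook integral in both situations (Theorem 1.5). It gives the joint cost of prescribed shapes for any family of regions. Unlike the hook integral, it is local: each point of the square carries a surface tension, and pays an explicit price for it. We know of no earlier large deviation principle for whole diagrams at time-like separation or for general densities. In §6 we deduce a closed-form Lagrangian for the first row (Theorem 6.1).

The proof compares a small rectangle with a cylinder. On a cylinder the Greene invariants agree, up to boundary terms, with the conserved quantities of a box-ball system, and the Bethe ansatz counts the words with given values of those quantities (§2). In §3 we pass to the continuum limit of this count. In §§4–5 we return to the plane.

Several ingredients come from earlier work. The counting formula is due to Kerov, Kirillov and Reshetikhin [KKR], [KR], and its link with energies of crystals to Sakamoto [Sa]. Its entropy was used for a fixed finite alphabet by Kuniba–Lyu–Okado [KLO]. Formulas related to our Lemma 2.3 appear in [LLPS] and [LPS]. Height functions and thin parallelograms were used in [Sj], and §4 adapts the blow-up method of [FM]. The literature on the first row is discussed in §6.

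## 1. The action and the main theorem

Let $Q=[0,1]^2$, with points $z=(u,v)$, and let $\rho$ be a continuous positive function on $Q$. Let $\Pi$ be the Poisson process of intensity $\theta\rho$, and put $N=\sqrt\theta$. A *chain* is a set of points ordered in the northeast direction. An *antichain* is ordered in the southeast direction.

For $D\subset Q$, let $\lambda(D)$ be the Robinson–Schensted shape of $\Pi\cap D$. By Greene's theorem [Gr], $\lambda_1+\dots+\lambda_K$ is the largest size of a union of $K$ chains. We write $\square(u,v)=[0,u]\times[0,v]$.

Fix a countable family of Jordan measurable subsets of $Q$ that contains all convex polygons with rational vertices. Its members are called *regions*. We encode their diagrams by
$$g_\theta(D,k)=\frac1\theta\sum_{i\le kN}\lambda_i(D),\qquad k\in\mathbb Q_{>0}\cup\{\infty\}.$$
Thus $g_\theta$ is a random element of a countable product of half-lines, which carries the product topology.

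For comparison, here is the classical result.

**Theorem 1.1** ([LS], [VK]). *Let $\rho=1$. Uniformly over diagrams $\lambda$ with at most $CN$ rows and columns,*
$$\log\operatorname{Prob}\{\lambda(Q)=\lambda\}=-\theta\Big(1+2\iint_{\lambda/N}\log\operatorname{hook}\Big)+o(\theta).$$

**Definition 1.2.** A *local state* is a pair $(t,w)$, where $t\ge0$ and $w:(0,\infty)^2\to[0,t]$ is a function $w(a,l)$, concave in $a$ and convex in $l$. Such a function is nondecreasing in $a$ and nonincreasing in $l$. We put $w(0,l)=w(0+,l)$. The *surface tension* of the state is
$$\Phi(j,a)=\inf_{l>0}\,\big(w(a,l)+lj\big),\qquad j,a\ge0. \tag{1.1}$$

The function $\Phi$ is concave, nondecreasing and right-continuous, with values in $[0,t]$. Every function with these properties comes from exactly one state, namely $w(a,l)=\sup_j(\Phi(j,a)-lj)$.

One should think of $t$ as the local density of points. Then $\Phi(j,a)$ is the largest density that can be collected by a bundle of chains crossing horizontal segments at rate $jN$ and vertical segments at rate $aN$.

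Put
$$H(x|y)=x\log\frac xy-x+y,\qquad K_q(m,p)=m\log\frac{m}{q(m+p)}+p\log\frac{p}{(1-q)(m+p)}.$$
Both functions are nonnegative, convex and homogeneous of degree one.

**Definition 1.3.** If $w(0+,l)=0$ and $w(a,0+)=t$ for all $a,l$, set
$$\mathcal I(t,w)=\int_0^\infty\!\!\int_0^\infty K_{\frac a{a+l}}\big(w_{ll},\,-w_{aa}\big)\,da\,dl. \tag{1.2}$$
Otherwise set $\mathcal I(t,w)=\infty$.

The second derivatives in (1.2) are nonnegative measures, and the integral makes sense by homogeneity. By the standard duality for convex functions of measures, it equals
$$\sup\iint\big(f_1w_{ll}-f_2w_{aa}\big), \tag{1.3}$$
the supremum being over smooth compactly supported $f_1,f_2$ with $ae^{f_1}+le^{f_2}\le a+l$. In particular, $\mathcal I$ is measurable and satisfies Jensen's inequality. It does not change when $w(a,l)$ is replaced by $w(ca,cl)$.

**Definition 1.4.** A *field* $\mathbf w$ is a measurable family of local states $(t_z,w_z)$, $z\in Q$, with $t$ integrable. Its *action* is
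$$\mathcal S(\mathbf w)=\int_Q\Big(H\big(t_z\,|\,\rho(z)\big)+\mathcal I(t_z,w_z)\Big)\,dz.$$
A *profile* is a function $\phi:Q\to\mathbb R$ that is nondecreasing in $u$ and nonincreasing in $v$. Profiles are differentiable almost everywhere [CC], and we write $\partial\phi=(\phi_u,-\phi_v)$. Set
$$g[\mathbf w](D,k)=\sup_{0\le\phi\le k}\int_D\Phi_z(\partial\phi(z))\,dz,\qquad g[\mathbf w](D,\infty)=\int_Dt_z\,dz.$$

**Theorem 1.5.** (i) *A field $\mathbf w$ is determined almost everywhere by $g[\mathbf w]$.*

(ii) *As $\theta\to\infty$, the random element $g_\theta$ satisfies the large deviation principle with speed $\theta$ and a good rate function. This function equals $\mathcal S(\mathbf w)$ at $g[\mathbf w]$, and is infinite at points not of this form.*

The contraction principle gives the following statement about the field of [BO].

**Corollary 1.6.** *Let $z_1,z_2,\ldots$ be finitely or countably many points of $Q$, in arbitrary position. The functions $g_\theta(\square(z_i),\cdot\,)$ jointly satisfy the large deviation principle with speed $\theta$ and rate*
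$$(g_i)\mapsto\inf\big\{\mathcal S(\mathbf w):\ g[\mathbf w](\square(z_i),\cdot\,)=g_i\ \text{for all }i\big\}.$$

**Remark 1.7.** The action vanishes only for $t=\rho$ and $w=\rho\,a/(a+l)$, see Remark 3.4. For $\rho=1$, formula (1.1) then gives $\Phi=2\sqrt{ja}-ja$ on $ja\le1$. This is the integrand predicted in [Sj, Conjecture 3.5].

**Remark 1.8.** If $\Phi$ is smooth with negative definite Hessian, then $w_{ll}\,da\,dl=dj\,da$ and $-w_{aa}\,da\,dl=\det D^2\Phi\,dj\,da$. So (1.2) is an entropy of the Monge–Ampère measure of the surface tension.

## 2. Greene invariants on a cylinder

Let $y=y_1\dots y_T$ be a word with real letters. Two consecutive letters of a subword form a *descent* if the second is strictly smaller, and an *ascent* otherwise.

**Definition 2.1.** For integers $a,l\ge1$, let $G(a,l;y)$ be the maximum, over $a$ disjoint and possibly empty subwords, of the score
$$\#\{\text{letters}\}-l\cdot\#\{\text{descents}\}.$$
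Let $G^*(a,l;y)$ be the maximum, over $l$ disjoint subwords, of $\#\{\text{letters}\}-a\cdot\#\{\text{ascents}\}$.

If the letters are placed on a circle, a subword becomes a chain on a cylinder, and a descent becomes a turn around it. Breaking ties between equal letters in increasing order changes neither $G$ nor $G^*$. For a concatenation we have
$$G(y)+G(y')-al\le G(yy')\le G(y)+G(y'). \tag{2.1}$$

**Lemma 2.2.** $G(a,l;y)+G^*(a,l;y)\ge T$.

*Proof.* We may assume that $y$ is a permutation. On $\{0,\dots,T\}^2$ consider the following network. The unit steps east and north have profit $0$, and the arcs $(i,T)\to(i,0)$ have profit $-l$. These arcs have infinite capacity. Each letter gives an arc $(i-1,y_i-1)\to(i,y_i)$ of profit $1$ and capacity $1$. Then $G$ is the maximal profit of a flow of value $a$ from $(0,0)$ to $(T,T)$.

By flow duality there is an integer function $\psi$, nondecreasing in both variables, with $\psi(i,T)\le\psi(i,0)+l$ and
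$$G=aR+U,\qquad R=\psi(T,T)-\psi(0,0).$$
Here $U$ is the number of letters along whose arcs $\psi$ does not increase. Give each of the other letters the label $\psi(i,y_i)$. There are at most $R$ labels, and letters with equal labels form a decreasing subword.

If $y_i$ has label $c$ and $i'<i$, then
$$\psi(i',y_{i'})\le\psi(i',0)+l\le\psi(i-1,y_i-1)+l<c+l.$$
Hence the labels in any one residue class modulo $l$ appear in nondecreasing order. The residue classes give $l$ subwords with $T-U$ letters and at most $R$ ascents. So $G^*\ge T-U-aR$. ∎

We identify a semistandard tableau with its Knuth class; see [Lo] for this and for crystal operators. Let $b$ be a rectangular tableau with $a$ rows and $l$ columns, and let $c$ be a letter. By Pieri's rule there are a unique tableau $b'$ of the same shape and a unique letter $c'$ with
$$c\,b\equiv b'\,c'.$$
The product has $a+\eta$ rows, where $\eta\in\{0,1\}$. Starting from $yb$, use this rule to move the rectangle to the left through the whole word $y$. Let $E(y,b)$ be the sum of the $T$ values of $\eta$.

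**Lemma 2.3.** *For every $b$ we have $|\,T-E(y,b)-G(a,l;y)\,|\le al$.*

*Proof.* After standardization we may assume that all letters are distinct. For words $x,x'$, let $G(x|x')$ be the maximal score of $a$ disjoint subwords of $xx'$ that have no descent between two letters of $x'$.

This number depends only on the Knuth class of $x'$. Indeed, it is determined by the maximal sizes of unions of $a$ increasing subwords of $x'$ lying above given thresholds $c_1,\dots,c_a$. Put in front of $x'$ an increasing block of $M>|x'|$ letters at each threshold, with the blocks in decreasing order. The maximal size in question is the $a$th Greene invariant of the new word, minus $aM$.

Now we claim that
$$G(xc\,|\,b)\le G(x\,|\,cb)=G(x\,|\,b'c')\le G(x\,|\,b')+1-\eta.$$
For the first inequality, suppose that a subword descends from $c$ into $b$. It has at most $l$ letters in $b$, so deleting them does not lower the score.

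The last inequality is clear if $\eta=0$. If $\eta=1$, write $b'$ as its column word. Then $c'$ is smaller than every letter of the last column. A subword that uses $c'$ avoids that column, so one of the $a$ letters of the column is unused and can replace $c'$.

Iterating, we get $G\le T-E+al$. Negating all letters preserves Knuth equivalence and transposes shapes, so the same argument gives $G^*\le E+al$. Lemma 2.2 completes the proof. ∎

We write $\Delta_a$ and $\Delta_l$ for the central second differences.

**Definition 2.4.** An *array of mass $t$* is a family of numbers $W(a,l)\in[0,t]$, $a,l\ge1$, such that
$$m:=\Delta_lW\ge0,\qquad p:=-\Delta_aW\ge0,$$
with the conventions $W(0,l)=0$ and $W(a,0)=t$. It has *rank $n$* if $W(a,l)=t$ for $a\ge n$.

A word in the alphabet $\{1,\dots,n\}$ is *Yamanouchi* if each suffix contains at least as many letters $i$ as letters $i+1$, for all $i$. Let $b^{a,l}$ be the rectangular tableau whose $i$th row consists of letters $i$. For a Yamanouchi word of length $T$, put $W_y(a,l)=T-E(y,b^{a,l})$ for $a<n$, and $W_y(a,l)=T$ for $a\ge n$.

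**Theorem 2.5** ([KKR], [KR], [Sa]; see also [KLO]). *$W_y$ is an integer array of mass $T$ and rank $n$. Each such array comes from exactly*
$$\prod_{a<n}\ \prod_{l\ge1}\binom{m(a,l)+p(a,l)}{m(a,l)}$$
*Yamanouchi words.*

In the language of these references, the word is a highest weight path read from right to left. The number $m(a,l)$ counts the rows of length $l$ in the $a$th partition of its rigged configuration, and $p(a,l)$ is the vacancy number.

For any word $y$ in $\{1,\dots,n\}$, let $y^\circ$ be the Yamanouchi word in its crystal component. A component has at most $(T+1)^{n^2}$ elements.

**Corollary 2.6.** *For $a<n$ we have $|G(a,l;y)-W_{y^\circ}(a,l)|\le5al$.*

*Proof.* Crystal operators commute with the moves $cb\mapsto b'c'$ and preserve the shapes of factors. So, acting on $yb$, they preserve $E$. Apply lowering operators to $yb$ until none is defined. The prefix then becomes the lowest word $y^-$ in the component of $y$. By Lemma 2.3, $|G(y)-G(y^-)|\le2al$. The same holds for $y^\circ$, and one more use of Lemma 2.3 gives the claim. ∎

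## 3. Large deviations for random words

### Fixed indices

For an array $W$ put
$$I(W)=\sum_{a,l\ge1}K_{\frac a{a+l}}\big(m(a,l),p(a,l)\big).$$

**Proposition 3.1.** *Let $y$ consist of $T$ independent uniform letters from $[0,1]$. Then $(G(a,l;y)/T)_{a,l\ge1}$ satisfies the large deviation principle in the product topology, with speed $T$. The rate is $I$ on arrays of mass $1$ and is infinite elsewhere.*

*Proof.* The state space is compact, so local bounds suffice. We use the identity
$$\sum_{j\ge1}\min(l,j)\,\Delta f(j)=-f(l). \tag{3.1}$$
It holds if $f(0)=0$ and the increments of $f$ tend to zero. The second condition is automatic when $f$ is bounded and the series converges. In particular, every array satisfies
$$W(a,l)=t-\sum_j\min(l,j)\,m(a,j). \tag{3.2}$$

*Step 1: a finite alphabet.* Put
$$q_n=\frac{a(n-a)}{(a+l)(n-a+l)},\qquad\text{so that}\qquad 1-q_n=\frac{l(n+l)}{(a+l)(n-a+l)}.$$
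For an array of rank $n$, let $I_n(W)=\sum_{a<n,\,l}K_{q_n}(m,p)$.

The functions $f_1=\log q_n$ and $f_2=\log(1-q_n)$ satisfy $\Delta_lf_1=\Delta_af_2$. Moreover, $f_1$ vanishes at $l=0$, $f_2$ vanishes at $a=0$ and $a=n$, and $\sum_lf_2(1,l)=-\log n$. By (3.2),
$$p(a,l)=t\,\delta_{a1}+\sum_j\min(l,j)\,\Delta_am(a,j),\qquad m(0,j)=m(n,j)=0.$$
Summation by parts in $a$, followed by (3.1), gives $\sum(mf_1+pf_2)=-t\log n$. The series converge absolutely, because $f_2=O(l^{-2})$ and $\sum_jj\,m(a,j)\le t$. Therefore
$$I_n(W)=t\log n-\sum_{a<n,\,l}\log\frac{(m+p)^{m+p}}{m^mp^p}. \tag{3.3}$$

Let $\bar y$ be a uniform word of length $T$ in $\{1,\dots,n\}$. By Theorem 2.5 and (3.3),
$$\operatorname{Prob}\{W_{\bar y^\circ}=W\}\le(T+1)^{n^2}e^{-I_n(W)}. \tag{3.4}$$
An integer array is given by $n-1$ partitions of size at most $T$, so there are $e^{O(\sqrt T)}$ of them.

Conversely, let $W$ have rank $n$ and mass $1$. We claim that $W_{\bar y^\circ}/T$ falls in any neighborhood of $W$ with probability at least $e^{-T(I_n(W)+o(1))}$. The sum in (3.3) has nonnegative terms, so it is lower semicontinuous. After mixing $W$ with a small multiple of the array $1-(1-a/n)_+^2$, we may thus assume that $p$ is bounded away from zero for $a<n$.

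Define $W_T$ by (3.2), with mass $T$ and with the numbers $\lfloor Tm\rfloor$. Then $W_T/T\to W$ uniformly, so $W_T$ is an integer array for large $T$. Theorem 2.5, Stirling's formula and Fatou's lemma give the claim.

*Step 2: rounding the letters.* Let $\bar y_i=\lceil ny_i\rceil$. Let $Z$ count the letters of $\bar y$ that equal one of the preceding $\sqrt n$ letters. In $a$ subwords, at most $aT/\sqrt n$ consecutive pairs are more than $\sqrt n$ places apart. Hence
$$0\le G(\bar y)-G(y)\le l\,(Z+aT/\sqrt n),\qquad\operatorname{Prob}\{Z\ge\varepsilon T\}\le2^Tn^{-\varepsilon T/2}.$$
By Corollary 2.6, the arrays $W_{\bar y^\circ}/T$ are exponentially good approximations of $G(y)/T$ as $n\to\infty$.

*Step 3: the upper bound.* Suppose that $\limsup T^{-1}\log\operatorname{Prob}\ge-R$ for every neighborhood of $W$. By Step 2 and (3.4), $W$ is a limit of arrays $W_i$ of mass $1$ and ranks $n_i\to\infty$, with $I_{n_i}(W_i)\le R+o(1)$. So $W$ is an array. Since $q_n\to a/(a+l)$, Fatou's lemma gives $I(W)\le R$.

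*Step 4: the lower bound.* Let $W$ have mass $1$. By Steps 1 and 2, it suffices to approximate $W$ by arrays of ranks $n\to\infty$ with $\limsup I_n\le I(W)$.

Extend $m$ and $p$ by zero to the axes. For $a,l\ge1$ we have
$$\Delta_am+\Delta_lp=-\delta_{(1,1)}. \tag{3.5}$$
Conversely, take a nonnegative solution of (3.5) with $p$ bounded and $\sum_jj\,m(a,j)<\infty$. By (3.1), formula (3.2) with $t=1$ then defines a function with $-\Delta_aW=p$.

This implies a minimality property:

(M) *If $(m,p)$ comes from an array of mass $1$, and $(m^0,p^0)\le(m,p)$ is a nonnegative solution of (3.5), then the two are equal.*

Indeed, $W^0-W$ is nonnegative, bounded and convex in $a$, and it vanishes at $a=0$. So it is zero.

Now consider a walk on the quadrant, started at $(1,1)$ and killed on the axes. At each step it chooses a coordinate and changes it by $\pm1$ with equal probabilities. Let $2m'$ and $2p'$ be the expected numbers of $a$-steps and $l$-steps made from a site. If they are finite, then $(m',p')$ solves (3.5), however the coordinates are chosen.

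Let the $q$-*walk* choose the $a$-coordinate with probability $q(a,l)$. Its Green function gives the smallest nonnegative solution $(m^0,p^0)$ of (3.5) that is proportional to $(q,1-q)$ at each site. Take $q=m/(m+p)$, with $q=a/(a+l)$ where $m+p=0$. By (M), $(m^0,p^0)=(m,p)$.

Run this $q$-walk for $r$ steps. Then switch to the $q_n$-walk, where $n>r+1$, killed also at $a=n$. The first stage contributes a finitely supported pair $(m^r,p^r)$. It is proportional to $(m,p)$ at each site and increases to $(m,p)$ as $r\to\infty$.

The second stage contributes a pair proportional to $(q_n,1-q_n)$. By irreducibility, it is bounded by a constant multiple of the pair of the $q_n$-walk started at $(1,1)$. That pair is in turn bounded by the second differences of the rank $n$ array $a(n+l)/(n(a+l))$, which have the same proportions. So the whole walk defines an array $W^{r,n}$ of rank $n$.

Since $K_q$ is subadditive and the second stage costs nothing,
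$$\limsup_{n\to\infty}I_n(W^{r,n})\le\sum K_{\frac a{a+l}}(m^r,p^r)\le I(W).$$
Let $r\to\infty$, with $n$ growing fast enough. Every limit point of $W^{r,n}$ is an array whose second differences dominate $(m,p)$. By (M), it equals $W$. ∎

### Large indices

For $L>0$ write $W^{[L]}(a,l)=W(\lfloor aL\rfloor,\lfloor lL\rfloor)$, and define $G^{[L]}$ in the same way.

**Lemma 3.2.** *Let $W_i$ be arrays of masses $t_i\to t$. Suppose that $L_i\to\infty$ and $W_i^{[L_i]}\to w$ pointwise. Then $\liminf I(W_i)\ge\mathcal I(t,w)$.*

*Proof.* If $ae^{f_1}+le^{f_2}\le a+l$, then $K_{a/(a+l)}(m,p)\ge mf_1+pf_2$. Take test functions as in (1.3), evaluate them at $(a/L_i,l/L_i)$, and sum by parts. This bounds $\liminf I(W_i)$ below by the integral (1.2).

It remains to treat the boundary conditions. Suppose that $w(0+,l_0)>0$. The choice $f_1=-\log2$, $f_2=\log(1+a/2l)$ gives $K\ge ap/(4l)-m$ for $a\le l$. By concavity and (3.2),
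$$\sum_{a\le2r}a\,p(a,l)\ge2W(r,l)-W(2r,l),\qquad\sum_{l\ge r}m(a,l)\le t_i/r.$$
Summing over $a\le2\lfloor\delta L_i\rfloor$ and $\varepsilon L_i\le l\le l_0L_i$, where $2\delta<\varepsilon$, we get
$$\liminf I(W_i)\ge\int_\varepsilon^{l_0}\frac{2w(\delta,l)-w(2\delta,l)}{4l}\,dl-\frac{2t\delta}\varepsilon.$$
This tends to infinity as $\delta\to0$ and then $\varepsilon\to0$. The other boundary condition follows from the symmetry $W(a,l)\mapsto t-W(l,a)$, which preserves $I$. ∎

**Lemma 3.3.** *If $\mathcal I(t,w)<\infty$, there are arrays $W_L$ of mass $t$ with $I(W_L)\le\mathcal I(t,w)$ and $W_L^{[L]}\to w$ as $L\to\infty$.*

*Proof.* Let $\gamma_a(x)=x^{a-1}e^{-x}/(a-1)!$, and put
$$W_L(a,l)=\iint\gamma_a(x)\gamma_l(x')\,w(x/L,x'/L)\,dx\,dx'.$$
The convergence follows from the law of large numbers. To prove the inequality we may take $L=1$, by dilation invariance.

Write $\mu=w_{ll}$ and $\nu=-w_{aa}$. We have $\gamma_{a+1}''=\Delta_a\gamma_a$, with $\gamma_0=\delta_0$. Using the boundary conditions on $w$, we obtain
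$$m(a,l)=\iint\gamma_a\gamma_{l+1}\,\mu,\qquad p(a,l)=\iint\gamma_{a+1}\gamma_l\,\nu.$$
So $W_1$ is an array.

Next, $K_{a/(a+l)}(m,p)=\min_Z\big(H(m|aZ)+H(p|lZ)\big)$, with the minimum attained at $Z=(m+p)/(a+l)$. Put $\zeta=(\mu+\nu)/(x+x')$ and try $Z=\iint\gamma_{a+1}\gamma_{l+1}\zeta$. Since $a\gamma_{a+1}=x\gamma_a$, the convexity and homogeneity of $H$ give
$$K_{\frac a{a+l}}(m,p)\le\iint\Big(\gamma_a\gamma_{l+1}\,H(\mu|x\zeta)+\gamma_{a+1}\gamma_l\,H(\nu|x'\zeta)\Big).$$
Sum over $a,l$ and use $\sum_{a\ge1}\gamma_a=1$. The result is at most (1.2). ∎

**Remark 3.4.** If $\mathcal I(t,w)=0$, then $I(W_L)=0$. By Step 4 there is only one array of mass $t$ with this property, namely $ta/(a+l)$. Hence $w=ta/(a+l)$.

A *Poisson word of mean $A$* has Poisson length of mean $A$ and independent uniform letters.

**Lemma 3.5.** *Let $L_i\to\infty$ and $L_i^2/A_i\to0$. Suppose that a Poisson word of mean $A_i$ lies in a set $\mathcal E_i$ with probability at least $e^{-A_i(R+o(1))}$. Then, along a subsequence, there are words $y^i\in\mathcal E_i$ and a local state such that*
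$$|y^i|/A_i\to t,\qquad G^{[L_i]}(y^i)/A_i\to w\ \text{ at rational points},\qquad H(t|1)+\mathcal I(t,w)\le R.$$

*Proof.* Lengths above $CA_i$ are negligible when $C$ is large. At a cost $e^{o(A_i)}$ we may therefore shrink $\mathcal E_i$ so that the length $T_i$ is constant on it, and so are the values of $G^{[L_i]}$ at the first $\lfloor\sqrt{A_i}\rfloor$ rational points. Pass to a subsequence with $T_i/A_i\to t$. Given the length, $\mathcal E_i$ has probability at least $e^{-A_iR_i}$, where $R_i\to R-H(t|1)$.

Concatenate $r$ independent words of length $T_i$ and let $r\to\infty$. Proposition 3.1 and (2.1) give an array $W_i$ of mass $T_i/A_i$ with $I(W_i)\le R_i$. At the chosen rational points it satisfies
$$\big|W_i^{[L_i]}-G^{[L_i]}/A_i\big|\le al\,L_i^2/A_i.$$
By concavity and convexity, a subsequence of $W_i^{[L_i]}$ converges to a local state. Apply Lemma 3.2. ∎

## 4. Limits of point configurations

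This section is deterministic. A *configuration* is a finite subset of $Q$ with no two points on a horizontal or vertical line.

A *labeling* of a configuration $S$ is an integer-valued profile that takes distinct values on the points of any antichain in $S$. Its level sets cut $S$ into chains. If $z'$ is southeast of $z$, let $\operatorname{dec}_S(z,z')$ be the largest size of an antichain of $S$ in the closed rectangle with corners $z,z'$.

**Proposition 4.1.** *Let $\theta\to\infty$ along a sequence. Let $\Pi_\theta$ be configurations whose counting measures, divided by $\theta$, converge weakly to $t_z\,dz$. Along a subsequence there is a field $\mathbf w=(t_z,w_z)$ such that the following holds for every region $D$ and profile $\phi$.*

(i) *Suppose that, along a further subsequence, sets $S_\theta\subset\Pi_\theta\cap D$ have labelings $X_\theta$ with $X_\theta/N\to\phi$ almost everywhere. Then $\limsup|S_\theta|/\theta\le\int_D\Phi_z(\partial\phi)$.*

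(ii) *There are sets $S_\theta\subset\Pi_\theta\cap D$ with labelings $X_\theta$ such that $X_\theta/N\to\phi$ uniformly and $|S_\theta|/\theta\to\int_D\Phi_z(\partial\phi)$.*

(iii) $g_\theta\to g[\mathbf w]$.

*Proof.* Take a closed rational square $B$ of side $r$, a positive rational pair $\xi=(j,a)$ and a rational $\varepsilon>0$. Consider the subsets $S\subset\Pi_\theta\cap B$ such that
$$\operatorname{dec}_S(z,z')\le N\big(j|u'-u|+a|v'-v|+\varepsilon r\big)\quad\text{whenever } z'\in B\text{ is southeast of }z\in B. \tag{4.1}$$
Pass to a subsequence along which their maximal size, divided by $\theta$, has a limit $M(B,\xi,\varepsilon)$ for all $B,\xi,\varepsilon$. Define
$$\Phi_z(\xi)=\inf_{\xi'>\xi,\ \varepsilon>0}\ \limsup_{B\ni z,\ |B|\to0}\frac{M(B,\xi',\varepsilon)}{|B|},\qquad\xi\in[0,\infty)^2.$$
This function is measurable in $z$, and nondecreasing and right-continuous in $\xi$. It is at most $t_z$ for almost every $z$.

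To prove (i), take a limit point of the normalized counting measures of $S_\theta$. It has a density $s\le t$. Let $z$ be an interior Lebesgue point of $s$ at which $\phi$ is differentiable. On a small square $B\ni z$, monotonicity shows that $X_\theta/N$ is eventually within $o(r)$ of the tangent plane of $\phi$. So $S_\theta\cap B$ satisfies (4.1) for any given $\xi>\partial\phi(z)$ and $\varepsilon$. Hence $s(z)\le\Phi_z(\partial\phi(z))$.

To prove (ii), fix a small rational $\delta>0$ and put $\varepsilon=\delta^2/3$. For almost every $z\in D$, choose a rational $\xi$ with $\partial\phi(z)<\xi<\partial\phi(z)+(\delta,\delta)$. There are arbitrarily small squares $B\ni z$ on which $\phi$ is within $\varepsilon r$ of its tangent plane, and for which
$$M(B,\xi,\varepsilon)\ge\int_B\big(\Phi_{z'}(\partial\phi(z'))-\delta\big)\,dz'.$$
By Vitali's theorem, finitely many disjoint such squares fill $D$ up to measure $\delta$. In each one take a maximal set satisfying (4.1), and delete its points within distance $\delta r$ of the boundary. Let $S_\theta$ be the union of what remains. The deleted frames have total area at most $4\delta$. So the loss in $|S_\theta|/\theta$ tends to zero with $\delta$, since $t$ is integrable.

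Join an antichain of $S_\theta$ into a southeast path from $z$ to $z'$. The path meets each square in an arc. If this arc has $\ell^1$-length $d$, and $\phi$ increases along it by $\Delta\phi$, then it carries at most $N(\Delta\phi+\delta d+\delta^2r)$ points. If it carries a point and is not the whole path, then $d\ge\delta r$. The total length is at most $2$, so
$$\operatorname{dec}_{S_\theta}(z,z')\le N\big(\phi(z')-\phi(z)+5\delta\big).$$
Now put $X_\theta(z')=\max_z\big(\lceil N\phi(z)\rceil+\operatorname{dec}_{S_\theta}(z,z')\big)$, where $z$ runs over the points weakly northwest of $z'$. This is a labeling, and it is within $5\delta N+1$ of $N\phi$. Letting $\delta\to0$ slowly and using (i), we get (ii).

Next take rational $\xi_1,\xi_2$, and a continuous profile with $\partial\phi$ equal to $\xi_1$ and $\xi_2$ on alternate parallel strips of equal width. Apply (ii), let the width tend to zero slowly, and apply (i) to the limiting affine profile. For every $D$ this gives
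$$\tfrac12\int_D\big(\Phi_z(\xi_1)+\Phi_z(\xi_2)\big)\le\int_D\Phi_z\big(\tfrac12(\xi_1+\xi_2)\big).$$
So $\Phi_z$ is concave for almost every $z$, and defines a field.

Finally, a union $S$ of at most $kN$ chains has the labeling $\operatorname{dec}_S((0,1),\cdot\,)$, with values in $[0,kN]$. Helly's selection theorem and (i) give the upper bound in (iii). Conversely, if $0\le\phi\le k$, the sets in (ii) are unions of $kN+o(N)$ chains. Discarding the $o(N)$ shortest chains gives the lower bound. ∎

For any field and fixed $l$, the function $w_z(\cdot,l)$ lies in the separable space $C[0,\infty]$. Call an interior point $z$ *regular* if it is a Lebesgue point of $t_z$, of $w_z(\cdot,l)$ and of $\Phi_z(j,a)$, for all positive rational $j,a,l$. Almost every point is regular.

Let $D$ shrink to a regular point $z$ while keeping its shape, and let $(\bar\jmath,\bar a)$ be the average of $\partial\phi$ over $D$. By (1.1) and Jensen's inequality, for rational $l$,
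$$\frac1{|D|}\int_D\Phi_{z'}(\partial\phi)\,dz'\le w_z(\bar a,l)+l\bar\jmath+o(1),\quad\text{uniformly in }\phi. \tag{4.2}$$

*Proof of Theorem 1.5 (i).* The values $g[\mathbf w](D,\infty)$ determine $t$. Fix positive rational $j,a$. Let $D$ be a parallelogram of width $\tau$, with two vertical sides of length $\sigma$ and two sides on level lines of $ju-av$. Take $k=a\sigma$.

The affine profile, shifted and truncated to $[0,k]$, gives $g[\mathbf w](D,k)\ge\int_D\Phi_{z'}(j,a)\,dz'$. Any profile with values in $[0,k]$ has $\bar a\le a$ and $\bar\jmath\le j+a\sigma/\tau$, as one sees by integrating along vertical and horizontal lines. Let $D$ shrink to a regular point $z$, and then let $\sigma/\tau\to0$. By (4.2), $g[\mathbf w](D,k)/|D|\to\Phi_z(j,a)$. ∎

The *word of a rectangle* $B$ lists the heights of its points from left to right. Suppose that $A$ disjoint subwords of it are given. Let $d(u)$ count their descents whose second point has abscissa at most $u$. Put
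$$X(u,v)=d(u)+\#\{\text{subwords whose last point with abscissa}\le u\text{ has height}\ge v\}. \tag{4.3}$$
This is a profile. At each point $(u,v)$ of the subwords we have $X(u,v)=X(u-,v)+1$, whether or not that point ends a descent. So $X$ is a labeling of the union of the subwords. It satisfies $d(u)\le X\le d(u)+A$, and the first inequality is strict on that union.

**Lemma 4.2.** *In the setting of Proposition 4.1, let $z$ be regular and let $a,l$ be rational. Let $y$ be the word of a rational rectangle $B\ni z$ of height $\sigma$ and width $\tau$. As $B$ shrinks with $\sigma/\tau$ fixed,*
$$\limsup_{\theta\to\infty}\Big|\frac{G^{[\sigma N]}(a,l;y)}{\theta|B|}-w_z(a,l)\Big|\le\frac{al\sigma}\tau+o(1),$$
*where the term $o(1)$ depends on the configurations only through $\mathbf w$.*

*Proof.* An optimal family has $d=O(N)$ descents, since its score is nonnegative. Along a subsequence, $d/N$ converges to some $d_0$, and the labeling (4.3), divided by $N$, converges to a profile. On $B$ this profile has $\bar a\le a$ and $\bar\jmath\le(d_0+a\sigma)/\tau$. The penalty for descents is $\theta(l\sigma d_0+o(1))$. So Proposition 4.1 (i) and (4.2) give the upper bound.

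For the lower bound, apply Proposition 4.1 (ii) to $ju-av$ on $B$, with $j>0$ rational. There is an integer $A=a\sigma N+o(N)$ such that, whenever the labels of two points differ by at least $A$, the point with the larger label is further east. The residue classes of the labels modulo $A$ therefore form $A$ subwords with at most $N(j\tau+a\sigma)+o(N)$ descents. After discarding the $o(N)$ shortest subwords, we get
$$\liminf G^{[\sigma N]}/\theta\ge\int_B\Phi_{z'}(j,a)\,dz'-l\sigma(j\tau+a\sigma).$$
Shrink $B$ and optimize over $j$. ∎

**Lemma 4.3.** *Let $\mathbf w^i$ and $\mathbf w$ be fields. Suppose that $t^i\to t$ in $L^1$, and that $w^i_z\to w_z$ at rational points for almost every $z$. Then $g[\mathbf w^i]\to g[\mathbf w]$.*

*Proof.* For $(j,a)\in[\delta,C]^2$, the infimum (1.1) can be restricted to a compact range of $l$ with arbitrarily small error. Hence $\Phi^i_z\to\Phi_z$ uniformly on $[\delta,C]^2$.

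If $0\le\phi\le k$, the profile $\phi+\delta(u-v+1)$ takes values in $[0,k+2\delta]$. Its slope lies in $[\delta,C]^2$ outside a set of measure $O(1/C)$. Since the $t^i$ are uniformly integrable,
$$g[\mathbf w](D,k)\le g[\mathbf w^i](D,k+2\delta)+o(1),$$
and likewise with the two fields exchanged. By concavity of $\Phi$ we have $g(D,ck)\le c\,g(D,k)$ for $c\ge1$. Let $\delta\to0$. ∎

## 5. Proof of the large deviation principle

All coordinates of $g_\theta$ are at most $|\Pi|/\theta$, so $g_\theta$ is exponentially tight. It therefore suffices to prove matching bounds for shrinking neighborhoods of each point $g$, see [DeZ, Theorem 4.1.11 and Lemma 1.2.18].

We may assume $\rho=1$. Indeed, the likelihood ratio is $\exp\big(\sum_{z\in\Pi}\log\rho(z)-\theta\int(\rho-1)\big)$. Near any $g$ it is $e^{O(\theta)}$. Near $g[\mathbf w]$ it changes $H(t|1)$ into $H(t|\rho)$, up to an arbitrarily small error.

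### Upper bound

Suppose that $\limsup\theta^{-1}\log\operatorname{Prob}\{g_\theta\in U\}\ge-R$ for all neighborhoods $U$ of $g$. We must show that $g=g[\mathbf w]$ with $\mathcal S(\mathbf w)\le R$.

The point $g$ is the limit of $g_\theta$ for some sequence of configurations. The Poisson tail bound gives $\sum_BH\big(g(B,\infty)\,\big|\,|B|\big)\le R$ for every partition of $Q$ into dyadic squares $B$. So the normalized counting measures have an absolutely continuous limit, and Proposition 4.1 gives $g=g[\mathbf w]$. By Theorem 1.5 (i), every sequence of configurations with $g_\theta\to g$ produces this same field.

Let $f$ be a bounded measurable function with $f(z)<H(t_z|1)+\mathcal I(t_z,w_z)$. Let $z$ be a regular Lebesgue point of $f$. For a finite set $F$ of rational pairs and $\varepsilon>0$, let $\mathcal E_B$ be the event that the word $y$ of $B$ satisfies
$$\Big|\frac{|y|}{\theta|B|}-t_z\Big|<\varepsilon,\qquad\Big|\frac{G^{[\sigma N]}(y)}{\theta|B|}-w_z\Big|<\varepsilon\ \text{ on }F.$$
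We can choose $F$ and $\varepsilon$ so that
$$\limsup\theta^{-1}\log\operatorname{Prob}\mathcal E_B\le-f(z)|B|\qquad\text{whenever }\sigma/\tau\le\varepsilon.$$
Otherwise, let $F$ increase to all rational pairs and let $\varepsilon\to0$. Lemma 3.5, with $L=\sigma N$ and $A=\theta|B|$, would then contradict the choice of $f$.

Fix a rational ratio $\sigma/\tau\le\varepsilon$ with $al\sigma/\tau<\varepsilon/2$ on $F$. Let $B\ni z$ be a small enough rational rectangle with this ratio. By Lemma 4.2, every sequence of configurations with $g_\theta\to g$ eventually lies in $\mathcal E_B$. So there is a neighborhood $U$ such that $g_\theta\in U$ implies $\mathcal E_B$ for large $\theta$.

By Vitali's theorem, there are finitely many disjoint such rectangles for which $\sum f(z_B)|B|$ is arbitrarily close to $\int f$. The events $\mathcal E_B$ are independent. Hence $R\ge\int f$, and so $R\ge\mathcal S(\mathbf w)$.

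### Lower bound

Let $\mathcal S(\mathbf w)<\infty$, and let $U$ be an open neighborhood of $g[\mathbf w]$. Averaging $\mathbf w$ over small dyadic squares does not increase the action. By Lemma 4.3 we may therefore assume that $\mathbf w$ is constant on each such square.

By the same lemma, there are a finite set $F$ of rational pairs and an $\varepsilon>0$ with the following property. Every field $\mathbf w'$ with $t'=t$ and $|w'_z-w_z|\le2\varepsilon$ on $F$, for almost every $z$, has $g[\mathbf w']\in U$. We may take $\varepsilon$ arbitrarily small.

The dyadic squares are independent, so consider one of them, with state $(t,w)$. If $t=0$, we require it to be empty. Otherwise magnify it by the factor $N$, so that the intensity becomes $1$.

*Good tiles.* Choose a large integer $L$ such that $aL$ and $lL$ are integers for $(a,l)\in F$. Put $M=\lfloor\sqrt L\rfloor$. Then choose a much larger multiple $T$ of $M$, and put $A=T/t$. By Lemma 3.3 and Proposition 3.1, a word of length $T$ satisfies
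$$|G(aL,lL;y)-A\,w(a,l)|\le\varepsilon A\quad\text{on }F \tag{5.1}$$
with probability at least $e^{-A(\mathcal I(t,w)+\varepsilon)}$.

For each $(a,l)\in F$, choose optimal families for $G$ and $G^*$ by a fixed rule. Record the positions at which their descents and ascents, respectively, end. The scores are nonnegative, so there are $O(T/L)$ such positions. Hence there are at most $\exp O(TL^{-1}\log L)$ possible records. Keep the record that is most likely among the words satisfying (5.1).

A *tile* is a rectangle of height $L$ and area $A$, cut into $T/M$ equal vertical slices. Call it *good* if each slice has exactly $M$ points, and its word satisfies (5.1) and has the chosen record. A slice has $M$ points with probability $\exp\big(-\frac MtH(t|1)-O(\log M)\big)$. So, for large $L$, a tile is good with probability at least
$$\exp\Big(-A\big(H(t|1)+\mathcal I(t,w)+2\varepsilon\big)\Big).$$

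Fill the square with a grid of tiles. Require all tiles to be good, and the leftover margin, of area $O(N)$, to be empty. Over all dyadic squares, this event has probability at least $\exp(-\theta(\mathcal S(\mathbf w)+2\varepsilon+o(1)))$.

It remains to show that the event implies $g_\theta\in U$ for large $\theta$. By Proposition 4.1, it suffices to check that every limit field $\mathbf w'$ of configurations in the event satisfies $|w'_z-w|\le2\varepsilon$ on $F$.

*Joining the chains.* Fix $(a,l)\in F$, and let $d$ be the recorded number of descents. In each tile take the optimal family for $G$, and delete its points in the slices where a descent ends. This removes at most $Md$ points. In the tile of column $i$ and row $r$, with rows counted downwards, label the remaining points by
$$X+i(d+aL)+r\,aL,$$
where $X$ is given by (4.3).

These labels increase strictly in the southeast direction. Within one tile we have seen this already. Between different columns it follows from $1\le X\le d+aL$. Between two tiles of one column it follows from $d(u)<X\le d(u)+aL$, because all tiles have the same function $d(u)$ on the retained slices.

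In magnified coordinates the labels differ by $O(1)$ from $ju-av+\mathrm{const}$, where $j=(d+aL)L/A$. So they extend to a labeling with the same property. For large $L$ and $T$, the labeled points have density at least
$$\frac{G+lLd-Md}{A}\ge w(a,l)+lj-2\varepsilon.$$
By Proposition 4.1 (i), $w'_z(a,l)\ge\Phi'_z(j,a)-lj\ge w(a,l)-2\varepsilon$.

*Joining the antichains.* Reflect the construction in a horizontal line and apply it to $G^*$. By Lemma 2.2 we obtain a number $j^*>0$ and a set $S^*$ of density at least
$$t-w(a,l)+aj^*-2\varepsilon.$$
It has integer labels that increase strictly in the northeast direction and differ by $O(1)$ from $j^*u+lv+\mathrm{const}$.

Now take any rational $j>0$ and any rational square $D$ inside the dyadic square. Let $S$ be given by Proposition 4.1 (ii) for the profile $ju-av$ on $D$. On $S\cap S^*$ the pair of labels is injective. It is within $o(N)$ of an affine map of determinant $jl+j^*a$. Hence
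$$|S\cap S^*|\le\theta|D|(jl+j^*a)+o(\theta).$$
Comparing with the total number of points in $D$, we find that almost everywhere
$$\Phi'_z(j,a)+\big(t-w(a,l)+aj^*-2\varepsilon\big)\le t+jl+j^*a.$$
Taking the supremum over $j$ gives $w'_z(a,l)\le w(a,l)+2\varepsilon$. This completes the proof of Theorem 1.5. ∎

## 6. The first row

The function $z\mapsto\lambda_1(\square(z))$ is the height function of polynuclear growth. For $\rho=1$ and a single point, its lower tail was obtained from the hook integral by Seppäläinen [Se] and Deuschel–Zeitouni [DZ]. For the corresponding space-time problem in the totally asymmetric exclusion process, Olla and Tsai [OT] proved upper and lower bounds that do not match.

Define a continuous function $J$ on $[0,\infty)$ by $J(s)=0$ for $s\ge1$, and
$$J\Big(\frac{\sin^2\psi}{\psi^2}\Big)=\frac1\pi\Big(\psi+\sin\psi\cos\psi-\frac{2\sin^2\psi}\psi\Big),\qquad0<\psi\le\pi.$$

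**Theorem 6.1.** *Let $z_1,\dots,z_r\in(0,1]^2$ be in arbitrary position, let $x_1,\dots,x_r>0$, and put $\Omega=\bigcup\square(z_i)$. Then*
$$\lim_{\theta\to\infty}\frac1\theta\log\operatorname{Prob}\big\{\lambda_1(\square(z_i))\le x_i\sqrt\theta\ \text{ for all }i\big\}=-\inf_h\int_\Omega\rho\,J\Big(\frac{h_uh_v}\rho\Big)\,du\,dv.$$
*The infimum is over the functions $h\ge0$ on $\Omega$ that are nondecreasing in both variables and satisfy $h(z_i)\le x_i$.*

We first need a Bethe ansatz computation on a ring. It parallels those of Derrida–Lebowitz [DL] and Derrida–Appert [DA] for the exclusion process. The surface tension of the five-vertex model [GKW] is a closely related quantity.

For a Poisson word $y$ of mean $A$, and for $\beta>0$, put
$$\Lambda_n(\beta)=\lim_{A\to\infty}\frac1A\log\mathbb E\,e^{-\beta nG(1,n;y)}.$$
By (2.1), the limit exists and equals the supremum over $A$.

**Lemma 6.2.** *As $n\to\infty$, $\Lambda_n(\beta)$ converges to the function $\Lambda(\beta)$ given by*
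$$\beta=\frac\psi\pi(1-\psi\cot\psi),\qquad\Lambda=\frac{\sin^2\psi-\psi^2}{\pi\psi},\qquad0<\psi<\pi.$$

*Proof.* Lift each letter $y_i$ to the set $y_i+\mathbb Z$. Let $V(x)$ be the maximum, over $x_0\le x$, of $\lfloor nx_0\rfloor$ plus the length of an increasing lifted subword in $(x_0,x]$. Then $V(x)=G(1,n;y)+nx+O(n)$.

The function $V$ has $n$ unit jumps per period, at points $x_1\le\dots\le x_n\le x_1+1$. A new letter moves the next jump above it down to its own position. This is Hammersley's process on a ring. Thus $G(1,n;y)=-\sum x_i+O(n)$, and one letter acts by the Markov operator
$$(Pf)(x)=\sum_{i=1}^n\int_{x_{i-1}}^{x_i}f(x_1,\dots,x_{i-1},x',x_{i+1},\dots,x_n)\,dx',\qquad x_0=x_n-1.$$

Let $\omega$ be the principal branch of the inverse function of $\omega e^\omega$. For $c>0$ put
$$\kappa_j=n\,\omega(ce^{\mathrm i\vartheta_j}),\qquad\vartheta_j=\frac{\pi(2j-n-1)}n,\qquad f(x)=\frac{\det[\kappa_j^{\,i}e^{\kappa_jx_i}]_{i,j=1}^n}{\det[\kappa_j^{\,i}]_{i,j=1}^n}.$$
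The $\kappa_j$ are distinct, and $\kappa_j^ne^{\kappa_j}$ does not depend on $j$.

Integrate the $i$th row of the numerator. The lower limit contributes a multiple of row $i-1$, or of row $n$ if $i=1$, and so it drops out. The upper limit divides the $j$th entry of the row by $\kappa_j$. Summing over $i$ gives
$$Pf=\Big(\sum_j\kappa_j^{-1}\Big)f.$$

The function $f$ is real and $f(0)=1$. A common shift of the $x_i$ by $x'$ multiplies $f$ by $e^{x'\sum\kappa_j}$. Modulo such shifts the state space is compact.

We claim that $f>0$ for all $c$. As $c\to0$, $f$ tends to $1$ locally uniformly, and positivity is an open condition on $c$. It is also a closed condition. Indeed, from any state the process can bring all the $x_i$ close together, where $f>0$. So if the eigenfunction $f$ is nonnegative, it has no zeros.

It follows that $f$ is comparable to $e^{\beta n\sum x_i}$, with $\beta=n^{-2}\sum\kappa_j$. For this $\beta$ we therefore have $\Lambda_n(\beta)=\sum\kappa_j^{-1}-1$.

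Both sums are Riemann sums. For $c>1/e$, the curve $\omega(ce^{\mathrm i\vartheta})$, $|\vartheta|<\pi$, ends at $\omega_*=-\psi\cot\psi+\mathrm i\psi$, and $\psi$ ranges over $(0,\pi)$ as $c$ varies. Along the curve, $\mathrm i\,d\vartheta=(1+1/\omega)\,d\omega$. Hence
$$\beta\to\frac1\pi\operatorname{Im}\Big(\omega_*+\frac{\omega_*^2}2\Big),\qquad\Lambda_n\to\frac1\pi\operatorname{Im}\Big(\log\omega_*-\frac1{\omega_*}\Big)-1.$$
These are the stated expressions. Since each $\Lambda_n$ is monotone, the lemma follows. ∎

Differentiation gives $\Lambda'(\beta)=-\sin^2\psi/\psi^2$. Consequently,
$$J(s)=\sup_{\beta>0}\big(-\Lambda(\beta)-\beta s\big). \tag{6.1}$$

*Proof of Theorem 6.1. Upper bound.* Let $h_\theta(z)=\lambda_1(\square(z))/N$. The admissible functions $h$ form a compact subset of $L^1(\Omega)$. So it suffices to bound the probability that $h_\theta$ is close to a given $h$.

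Let $h$ have gradient $(j,l)$ at an interior point $z$, and fix $l'>l$. Take a small rectangle $B\ni z$ of height $\sigma$ and width $\tau$, with $\sigma/\tau$ fixed. If $h_\theta$ is close enough to $h$, monotonicity keeps it within $(l'-l)\sigma/3$ of the tangent plane on $B$. For large $\theta$, a chain in $B$ of horizontal extent $\tau'$ then has at most $N(j\tau'+l'\sigma)$ points.

Put $n=\lceil l'\sigma N\rceil$. Cutting a subword at its descents, we get $G(1,n;y)\le Nj\tau+n$ for the word of $B$. The process $\Pi\cap B$ contains a homogeneous Poisson process of intensity $\theta\rho_B$, where $\rho_B=\min_B\rho$. By Chebyshev's inequality, Lemma 6.2 and (6.1), this bound on $G$ has probability at most
$$\exp\Big(-\theta|B|\,\rho_B\,J\Big(\frac{jl'+l'^2\sigma/\tau}{\rho_B}\Big)+o(\theta)\Big).$$
Choose $l'$ close to $l$ and $\sigma/\tau$ small. Vitali's theorem and independence give the upper bound, as in §5.

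*Lower bound.* We first show that for each $s>0$ there is a local state with
$$H(t^s|1)+\mathcal I(t^s,w^s)\le J(s),\qquad w^s(a,1)\le sa. \tag{6.2}$$
For $s\ge1$, take $t^s=1$ and $w^s=a/(a+l)$. For $s<1$, let $A_n$ grow fast with $n$. Since $\Lambda$ is differentiable, the Gärtner–Ellis lower bound shows that $nG(1,n;y)\le(s+o(1))A_n$ with probability at least $e^{-A_n(J(s)+o(1))}$. We also have $G(a,n;y)\le a\,G(1,n;y)$. So Lemma 3.5, with $L=n$, gives (6.2).

Now take an admissible $h$. Multiply it by a constant slightly below $1$ and add a very small multiple of $u+v$. This changes the integral arbitrarily little. We may therefore assume that $h$ is strictly increasing, has positive derivatives, and satisfies $h(z_i)<x_i$.

Let $s(z)>0$ be a measurable approximation from below to $h_uh_v/\rho$ that takes countably many values. On $\Omega$ put
$$t_z=\rho\,t^{s(z)},\qquad w_z(a,l)=\rho\,w^{s(z)}(a/h_v,\,l/h_v),$$
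and use the state of Remark 1.7 elsewhere. Then $\mathcal S(\mathbf w)\le\int_\Omega\rho J(s(z))$.

Taking $l=h_v$ in (1.1) gives $\Phi_z(\partial\phi)\le h_v\phi_u-h_u\phi_v$. The right side is the Jacobian of the map $(\phi,h)$. This map becomes injective when an arbitrarily small multiple of $u-v$ is added to $\phi$. By the area formula,
$$g[\mathbf w](\square(z_i),k)\le k\,h(z_i)<kx_i.$$

Fix a small rational $k$ and put $K=\lfloor kN\rfloor$. By Theorem 1.5, with probability at least $e^{-\theta(\mathcal S(\mathbf w)+o(1))}$, the first $K$ rows of each $\lambda(\square(z_i))$ have at most $Kx_iN$ boxes. On this event, mark a largest union of $K$ chains in each $\square(z_i)$. At most $k\theta\sum x_i$ points are marked. An unmarked chain in $\square(z_i)$ has at most $\lambda_{K+1}\le x_iN$ points.

Finally, delete each point of $\Pi$ independently with probability $k$, and add an independent Poisson process of intensity $k\theta\rho$. This preserves the law of $\Pi$. With conditional probability at least $k^{k\theta\sum x_i}e^{-k\theta\int\rho}$, all marked points are deleted and nothing is added. The event in the theorem then occurs. Letting $k\to0$ completes the proof. ∎
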